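\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,fullpage}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\ex}{ex}
\newcommand{\E}{\mathbb E}
\newcommand{\Ent}{\mathbb H}
\newcommand{\Q}{\mathcal Q}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}
\newcommand{\bU}{\mathbf U}
\newcommand{\bW}{\mathbf W}
\newcommand{\eps}{\varepsilon}
\let\leq\leqslant
\let\geq\geqslant

\title{Finding blowups one message at a time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Mubayi recently proved that an $N$-vertex $k$-uniform hypergraph with $\gamma N^h$ copies of an $h$-vertex hypergraph $H$ contains an $H$-blowup of order $c_H(\gamma)(\log N)^{1/(k-1)}$. We reduce the problem of bounding $c_H(\gamma)$ from below to a communication problem in random hypergraphs. This gives $c_H(\gamma)\geq\gamma^{1/(k+1)+o(1)}$, improving the exponent $1/2$ of Fox, Wigderson and Zhou for graphs and the exponent $1/(k-1)$ of Mubayi for hypergraphs. It also gives an Erd\H os--Stone theorem for every hypergraph with polynomial dependence on the excess density, and shows that the growth rate of the Ramsey number of a blowup is polynomial in the number of colors, where the previous bound was of tower type.
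\end{abstract}

\maketitle

\section{Introduction}

Let $H$ be a $k$-uniform hypergraph, or \emph{$k$-graph}, with $k\geq2$ and at least one edge. The \emph{blowup} $H[t]$ has a class of $t$ vertices for each vertex of $H$, and a complete $k$-partite $k$-graph for each edge. The K\H ov\'ari--S\'os--Tur\'an theorem \cite{KST} and its extension by Erd\H os \cite{Erdos} find large blowups of a single edge in any dense $k$-graph. The following generalization is due to Nikiforov \cite{Nik1,Nik2} for $k=2$. For $k\geq 3$ it was a problem of R\"odl and Schacht \cite{RS}, which Mubayi \cite{Mubayi} has just solved.

\begin{theorem}\label{thm:known}
Let $H$ be a $k$-graph on $h$ vertices and let $\gamma>0$. There is $c>0$ such that, for large $N$, every $N$-vertex $k$-graph with at least $\gamma N^h$ copies of $H$ contains $H[t]$ with $t\geq c(\log N)^{1/(k-1)}$.
\end{theorem}

Write $c_H(\gamma)$ for the supremum of the admissible constants $c$. Random $k$-graphs show that $c_H(\gamma)=O_H\big((\log\frac1\gamma)^{-1/(k-1)}\big)$. For graphs, Nikiforov's lower bound was improved to $\gamma^{1+o(1)}$ by R\"odl and Schacht \cite{RS}, to $\gamma^{1-1/e(H)+o(1)}$ by Fox, Luo and Wigderson \cite{FLW}, and to $\gamma^{1/2+o(1)}$ by Fox, Wigderson and Zhou \cite{FWZ}. The last authors identify $1/2$ as an apparent limit of their method, and express the hope of treating hypergraphs. For triangle-free graphs the random bound is the truth, by a theorem of Gir\~ao, Hunter and Wigderson \cite{GHW}. For general $k$, Mubayi's proof gives $c_H(\gamma)=\Omega_H(\gamma^{1/(k-1)})$.

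Our first result improves the exponent in every uniformity.

\begin{theorem}\label{thm:main}
For every $k$-graph $H$, we have $c_H(\gamma)\geq\gamma^{1/(k+1)+o(1)}$ as $\gamma\to0$.

More precisely, let $H$ have $h$ vertices, let $0<\gamma\leq\frac12$, and let $N$ be large in terms of $H$ and $\gamma$. Then every $N$-vertex $k$-graph with at least $\gamma N^h$ copies of $H$ contains $H[t]$ with
\[
t\geq\delta_H\,\gamma^{1/(k+1)}\left(\frac{\log N}{\log\frac1\gamma}\right)^{1/(k-1)},
\]
where $\delta_H>0$ depends only on $H$.
\end{theorem}

The gain is much larger in the two main applications of Theorem~\ref{thm:known}. In both, the number of copies of $H$ may be extremely small, and our method makes this number irrelevant. The \emph{degeneracy} of $H$ is the least $d$ for which the vertices can be ordered so that each is the last vertex of at most $d$ edges. Thus $d\leq\binom{h-1}{k-1}$.

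The first application is the Erd\H os--Stone problem. Let $\pi(H)$ be the Tur\'an density of $H$. Mubayi deduced from Theorem~\ref{thm:known} that edge density $\pi(H)+\eps$ forces a blowup of order $(\log N)^{1/(k-1)}$, confirming a conjecture of Bollob\'as, Erd\H os and Simonovits \cite{BES}. His constant comes from supersaturation \cite{ES}, and so depends on how fast the Tur\'an numbers of $H$ converge. We obtain a polynomial dependence for every $H$.

\begin{theorem}\label{thm:ES}
Let $H$ be a $k$-graph of degeneracy $d$, let $0<\eps\leq\frac12$, and let $N$ be large in terms of $H$ and $\eps$. Every $N$-vertex $k$-graph with at least $(\pi(H)+\eps)\binom Nk$ edges contains $H[t]$ with
\[
t\geq\delta_H\left(\frac{\eps^{d-1}\log N}{\log\frac1\eps}\right)^{1/(k-1)}.
\]
\end{theorem}

The second application concerns the $q$-color Ramsey number $r(H[t];q)$. A bound of the form $2^{Ct^{k-1}}$ was proved by Conlon, Fox and Sudakov \cite{CFS} for $k=3$, with $C$ exponential in a $q$-color graph Ramsey number. Mubayi proved such a bound for all $k$, with $C$ a power of the $q$-color Ramsey number of a $k$-uniform clique. For large cliques, both constants grow like towers in $q$.

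\begin{theorem}\label{thm:ramsey}
Let $H$ be a $k$-graph of degeneracy $d$ and let $q\geq2$. If $t$ is large in terms of $H$ and $q$, then
\[
\log r(H[t];q)\leq C_H\,(q^{d-1}\log q)\,t^{k-1},
\]
where $C_H$ depends only on $H$.
\end{theorem}

These three theorems need $N$ or $t$ to be large. At a small cost in the exponent, we can also let $\gamma$ tend to $0$ with $N$.

\begin{theorem}\label{thm:uniform}
Let $k\geq3$ and let $H$ be a $k$-graph on $h$ vertices. For all $N$ and all $\gamma>0$, every $N$-vertex $k$-graph with at least $\gamma N^h$ copies of $H$ contains $H[t]$ with $t=\lfloor\delta_H\gamma^{1/k}(\log N)^{1/(k-1)}\rfloor$.
\end{theorem}

We do not obtain the logarithmic dependence on $\gamma$ that random hypergraphs suggest. What we do obtain is a general mechanism with two parts. Proposition~\ref{prop:protocol} converts any communication protocol that finds one copy of $H$ into a large blowup, at a price proportional to the number of bits sent. Theorem~\ref{thm:regular} shows that, at a price of lower order, any host may be replaced by a quasirandom one.

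The closest earlier work is Mubayi's. He records the edges spanned by $h$ random lists of vertices, and then copies the link of one position to all other positions using H\"older's inequality. We use an entropy version of this step that preserves the distribution of a transversal exactly, which allows it to be repeated with additive losses. Conditionally independent copies are familiar from the entropy approach to Sidorenko's conjecture \cite{LS,CKLL}. The energy increment in Theorem~\ref{thm:regular} follows Frieze and Kannan \cite{FK}, and the idea of regularizing through the links of random vertices appears in work of Ishigami \cite{Ishigami}. Our protocols are a variant of the number-on-the-forehead model \cite{CFL}.

Section~\ref{sec:overview} outlines the argument and Section~\ref{sec:prelims} collects the preliminaries. The two parts of the mechanism are proved in Sections~\ref{sec:basic} and~\ref{sec:regular}. Theorems~\ref{thm:main}, \ref{thm:ES} and~\ref{thm:ramsey} are deduced in Section~\ref{sec:bounds}, and Theorem~\ref{thm:uniform} in Section~\ref{sec:uniform}. We end with some remarks in Section~\ref{sec:conclusion}.

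\section{Proof overview}\label{sec:overview}

We think of a candidate blowup as an array of vertices with $h$ rows of length $t$. A transversal picks one entry from each row, and we want every transversal to be a copy of $H$. The \emph{cost} of a random array is the amount by which its entropy falls short of the maximum. If we can produce a blowup at cost $Kt^k$, then we can take $t^{k-1}$ of order $(\log N)/K$. So the task is to make $K$ small.

Suppose that we ask a yes-or-no question about the entries in $k$ of the rows, once for every transversal. There are $t^k$ answers, so learning them raises the cost by at most $t^k$. Now pick a transversal at random. In each row in turn, replace all entries by independent copies of the picked entry, conditioned on the other rows and on the answers. This does not raise the cost. Afterwards every transversal gives the same answer, and every transversal has the distribution that the picked one had.

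Since the distribution has not changed, we can ask another question, chosen in light of the first answer, and continue. A conversation of $b$ bits therefore costs $bt^k$. To make conversations useful, we let each entry of the array be a short \emph{list} of vertices. There is one player for each edge of $H$, who sees only the lists belonging to that edge. If the players can point to a copy of $H$ in their lists with constant probability, then we may take $K=O(b)$.

For example, take the triangle, with three independent random graphs of density $p=\gamma^{1/3}$. The first player names an edge $xy$. The second names about $1/p$ neighbors of $x$ in the third list. The third reports which of these are adjacent to $y$. This takes $O(p^{-1}\log\frac1p)$ bits, which is the source of the exponent $1/3$ for graphs.

It remains to make an arbitrary host look random. If one of the $k$-graphs spanned by the array is not quasirandom, the links of a few random positions witness this. These links contain only $O(t^{k-1})$ bits. Revealing them and copying as above increases a bounded energy, so after boundedly many rounds the array is quasirandom. The total cost is $O(t^{k-1})$, with a constant that may be huge but is harmless next to $t^k$. This is also why the Tur\'an and Ramsey numbers of $H$ disappear from our bounds: they enter only through this constant.

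\section{Preliminaries}\label{sec:prelims}

Logarithms are to base $2$, all random variables take finitely many values, and $\Ent$ denotes entropy. The vertex set of $H$ is $[h]$. We view a host $G$ on an $N$-element set $V$ as a symmetric subset of $V^k$, or as its indicator function. It is harmless to let $G$ contain tuples with repeated entries. We write $\rho(F,G)$ for the probability that a uniformly random map $V(F)\to V$ is a homomorphism from $F$ to $G$. If $G$ has $\gamma N^h$ copies of $H$, then $\rho(H,G)\geq\gamma$.

\subsection{Arrays and their cost}

Let $\Omega_1,\dots,\Omega_m$ be nonempty finite sets. A \emph{$t$-array} is a family $X=(X_{i,u})_{i\in[m],u\in[t]}$ with $X_{i,u}\in\Omega_i$. Its \emph{transversals} are the tuples $X_\bu=(X_{i,u_i})_{i\in[m]}$ for $\bu\in[t]^m$. A \emph{random transversal} is $X_\bU$, where $\bU$ is uniform and independent of $X$. The \emph{density} of a set of $t$-arrays is the fraction of all $t$-arrays that it contains. Thus $\rho(H[t],G)$ is the density of the set of $t$-arrays over $V$ with $h$ rows whose transversals are all homomorphisms from $H$ to $G$.

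For a random $t$-array $X$ and a random variable $\Theta$, put
\[
\cost(X\mid\Theta)=t\sum_i\log|\Omega_i|-\Ent(X\mid\Theta),
\]
and define $\cost(X)$ and $\cost(X\mid\Theta=\theta)$ in the same way.

\begin{lemma}\label{lem:cost}
The following hold for all random variables $\Theta$ and $P$.
\begin{enumerate}[label=(\alph*)]
\item $\cost(X)\leq\cost(X\mid\Theta)$ and $\cost(X\mid\Theta,P)\leq\cost(X\mid\Theta)+\Ent(P\mid\Theta)$.
\item If $\Pr(\Theta\in S)\geq\zeta>0$, then for some $\theta\in S$ of positive probability, the support of $X$ given $\Theta=\theta$ has density at least $2^{-\cost(X\mid\Theta)/\zeta}$.
\item If $\Pr(X\in\Q)\geq\zeta>0$, then $\Q$ has density at least $2^{-(\cost(X)+1)/\zeta}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from the chain rule. For (b), note that $\cost(X\mid\Theta)$ is the average of the nonnegative numbers $\cost(X\mid\Theta=\theta)$, and that entropy is at most the logarithm of the size of the support. For (c), apply (a) and (b) with $\Theta$ the indicator of $X\in\Q$.
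\end{proof}

We pass from homomorphisms to copies as in \cite{Mubayi}.

\begin{lemma}\label{lem:distinct}
Let $K\geq1$, $T=2ht$ and $N>2^{3KT^{k-1}}$. Any set of $T$-arrays over $V$ with $h$ rows and density at least $2^{-KT^k}$ contains an array from which we can choose $t$ entries in each row, all $ht$ of them distinct. In particular, if $\rho(H[T],G)\geq2^{-KT^k}$, then $G$ contains $H[t]$.
\end{lemma}

\begin{proof}
If some array in the set has at least $ht$ distinct entries in every row, choose greedily. Otherwise
\[
2^{-KT^k}\leq h\binom N{ht}\left(\frac{ht}N\right)^{2ht}\leq h\left(\frac{eht}N\right)^{ht}.
\]
Taking $(ht)$th roots and using $eh^{1/h}\leq4$, we get $N\leq2T\cdot2^{2KT^{k-1}}\leq2^{3KT^{k-1}}$, a contradiction.
\end{proof}

\subsection{Quasirandomness}

For a $k$-set $e$ and a function $f\colon[T]^e\to\mathbb R$, the \emph{box norm} is defined by
\[
\|f\|_\square^{2^k}=\E_{\bu^0,\bu^1\in[T]^e}\prod_{\omega\in\{0,1\}^e}f(\bu^\omega),\qquad\text{where }\bu^\omega=(u_i^{\omega_i})_{i\in e}.
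\]
We use two standard facts (see \cite{Gowers}). This is a norm, and if $g_i\colon[T]^e\to[-1,1]$ does not depend on coordinate $i$ for each $i\in e$, then
\begin{equation}\label{eq:CS}
\Big|\E\,f\prod_{i\in e}g_i\Big|\leq\|f\|_\square.
\end{equation}
A function $f\colon[T]^e\to\{0,1\}$ with mean $\alpha$ has \emph{density} $\alpha$, and is \emph{$\eta$-quasirandom} if $\|f-\alpha\|_\square\leq\eta$. For a $T$-array $X$ over $V$ and a $k$-set $e$ of rows, define $G^X_e\colon[T]^e\to\{0,1\}$ by $G^X_e(\bu)=G((X_{i,u_i})_{i\in e})$.

\begin{lemma}\label{lem:counting}
For each $e\in E(H)$, let $f_e\colon[T]^e\to\{0,1\}$ be $\eta$-quasirandom with density $\alpha_e$. Choose $u_{i,a}\in[T]$ independently and uniformly for $i\in[h]$ and $a\in[s]$. Consider the $n=e(H)s^k$ bits $f_e((u_{i,a_i})_{i\in e})$, for $e\in E(H)$ and $\mathbf a\in[s]^e$. The probability that they take any prescribed values is within $n\eta$ of what it would be if they were independent with means $\alpha_e$.
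\end{lemma}

\begin{proof}
The probability is the expectation of a product of $n$ factors of the form $f_e$ or $1-f_e$. Different factors depend on different $k$-sets of variables. Replace the factors by their means one at a time. By \eqref{eq:CS}, each replacement changes the expectation by at most $\eta$.
\end{proof}

\section{The basic iteration}\label{sec:basic}

All of our results rest on the following lemma.

\begin{lemma}[Copying]\label{lem:copy}
Let $X$ be a random $t$-array with $m$ rows, let $\Theta$ be a random variable, and let $\bU\in[t]^m$ be uniform and independent of $(X,\Theta)$. There is a random $t$-array $X'$, defined jointly with these, such that
\begin{enumerate}[label=(\roman*)]
\item $\cost(X'\mid\Theta,\bU)\leq\cost(X\mid\Theta)$, and
\item for every $\bv\in[t]^m$, the triples $(\Theta,\bU,X'_\bv)$ and $(\Theta,\bU,X_\bU)$ have the same distribution.
\end{enumerate}
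\end{lemma}

\begin{proof}
Set $X^0=X$. Suppose that $X^{i-1}$ has been defined using only the coordinates $U_1,\dots,U_{i-1}$ of $\bU$. Write $\Phi=(\Theta,U_1,\dots,U_{i-1})$, and let $Y$ consist of the rows of $X^{i-1}$ other than row $i$. Form $X^i$ by keeping $Y$ and replacing row $i$ as follows. Given $\Phi$, $Y$ and $U_i=u$, its $t$ entries are independent, each with the conditional distribution of $X^{i-1}_{i,u}$ given $(\Phi,Y)$.

Since $U_i$ is uniform and independent of $(\Phi,X^{i-1})$, subadditivity gives
\[
\Ent(X^i\mid\Phi,U_i)=\Ent(Y\mid\Phi)+t\cdot\frac1t\sum_{u=1}^t\Ent(X^{i-1}_{i,u}\mid\Phi,Y)\geq\Ent(X^{i-1}\mid\Phi).
\]
Hence $X'=X^m$ satisfies (i).

For each $v\in[t]$, the tuples $(\Phi,U_i,Y,X^i_{i,v})$ and $(\Phi,U_i,Y,X^{i-1}_{i,U_i})$ have the same distribution. The later coordinates of $\bU$ are independent of both. It follows that the distribution of
\[
\big(\Theta,\ \bU,\ X^i_{(v_1,\dots,v_i,U_{i+1},\dots,U_m)}\big)
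\]
does not change when $i$ is replaced by $i-1$. Comparing $i=m$ with $i=0$ gives (ii).
\end{proof}

\begin{definition}
A \emph{protocol} on $\Omega_1\times\dots\times\Omega_h$ is a fixed sequence of rounds. Round $j$ has a \emph{speaker} $I_j\subseteq[h]$ with $|I_j|\leq k$, and a length $b_j$. On input $x$, the $j$th \emph{message} is a string of $b_j$ bits determined by $(x_i)_{i\in I_j}$ and the earlier messages. The sequence of messages is the \emph{transcript} of $x$, and $\sum_jb_j$ is the \emph{length} of the protocol.

Suppose that $\Omega_i=V_i^{s_i}$ with $V_i\subseteq V$, so that each $x_i$ is a list $x_i[1],\dots,x_i[s_i]$ of vertices. A transcript \emph{certifies} $H$ in $G$ if there are indices $a_1,\dots,a_h$ such that $i\mapsto x_i[a_i]$ is a homomorphism from $H$ to $G$ for every input $x$ with that transcript.
\end{definition}

\begin{proposition}\label{prop:protocol}
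Fix a protocol of length $b$, and let $X$ be a random $t$-array over $\Omega_1,\dots,\Omega_h$.
\begin{enumerate}[label=(\alph*)]
\item There are a random $t$-array $X'$ and a random variable $\Theta$ with
\[
\cost(X'\mid\Theta)\leq\cost(X)+bt^k,
\]
such that all transversals of $X'$ have the same transcript, this transcript is determined by $\Theta$, and random transversals of $X'$ and $X$ have the same distribution.
\item Suppose that $\Omega_i=V_i^{s_i}$, and that the transcript of a random transversal of $X$ certifies $H$ in $G$ with probability at least $\zeta>0$. Then
\[
\rho(H[t],G)\geq2^{-(\cost(X)+bt^k)/\zeta}\prod_{i=1}^h\left(\frac{|V_i|}N\right)^t.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
We prove (a) by induction on the number of rounds. With no rounds, take $X'=X$ and $\Theta$ constant. Suppose that $(X',\Theta)$ works for the first $j-1$ rounds. Let $P=(P_\bu)_{\bu\in[t]^h}$, where $P_\bu$ is the $j$th message of $X'_\bu$. All transversals share their first $j-1$ messages, so $P_\bu$ depends only on the coordinates of $\bu$ in $I_j$. Hence $\Ent(P)\leq b_jt^k$.

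Apply Lemma~\ref{lem:copy} to $X'$ and $(\Theta,P)$, obtaining $X''$, and set $\Theta'=(\Theta,P,\bU)$. By Lemma~\ref{lem:cost}(a), the cost grows by at most $b_jt^k$. The first $j-1$ messages of $X'_\bU$ are those determined by $\Theta$, and its $j$th message is $P_\bU$. By Lemma~\ref{lem:copy}(ii), the same holds with probability $1$ for every transversal of $X''$, and every such transversal is distributed as $X'_\bU$. This completes the induction.

For (b), take $(X',\Theta)$ from (a). The transcript determined by $\Theta$ certifies $H$ with probability at least $\zeta$. By Lemma~\ref{lem:cost}(b), there are a certifying transcript and a set of $t$-arrays of density at least $2^{-(\cost(X)+bt^k)/\zeta}$ whose transversals all have this transcript. Let $a_1,\dots,a_h$ be its indices, and replace each list in row $i$ by its $a_i$th entry. This map takes the uniform distribution to the uniform distribution on $t$-arrays over $V_1,\dots,V_h$. It sends every array in our set to a homomorphism from $H[t]$ to $G$.
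\end{proof}

\section{Passing to a quasirandom array}\label{sec:regular}

The next theorem plays the role of the hypergraph regularity lemma. It needs no partitions of the sets of size less than $k$, and its cost is smaller by a factor of $T$ than that of a single message.

\begin{theorem}\label{thm:regular}
For all $m\geq k$, $q\geq1$ and $\eta>0$, there is $C$ such that the following holds. For all hosts $G_1,\dots,G_q$ on $V$ and every $T\geq1$, there is a random $T$-array $X$ over $V$ with $m$ rows such that
\begin{enumerate}[label=(\alph*)]
\item $\cost(X)\leq CT^{k-1}$,
\item every transversal of $X$ is uniformly distributed on $V^m$, and
\item with probability at least $1-\eta$, the function $(G_c)^X_e$ is $\eta$-quasirandom for every $c\in[q]$ and every $k$-set $e\subseteq[m]$.
\end{enumerate}
\end{theorem}

\begin{proof}
Consider the $r=q\binom mk$ functions on $V^m$ of the form $f(x)=G_c((x_i)_{i\in e})$, and write $f^X=(G_c)^X_e$. Let $\delta=\eta(\eta/2)^{2^k}/r$.

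Call $(X,\Theta)$ \emph{admissible} if $X$ satisfies (b) and the distribution of $(\Theta,X_\bu)$ is the same for all $\bu$. For such a pair, let $p_f=\E[f(X_\bu)\mid\Theta]$, and define its \emph{energy} to be $\sum_f\E\,p_f^2$. This lies in $[0,r]$. We start with $X$ uniform and $\Theta$ constant, an admissible pair of cost $0$.

Suppose that $(X,\Theta)$ is admissible and that some $f$, with $k$-set $e$, satisfies
\begin{equation}\label{eq:irregular}
\E\,\|f^X-p_f\|_\square^{2^k}>\delta.
\end{equation}
Let $\bW\in[T]^m$ be uniform and independent of $(X,\Theta)$. Let $P$ record the values $f^X(\bu)$ at all $\bu\in[T]^e$ that agree with $\bW$ in at least one coordinate. Given $\bW$, this takes at most $kT^{k-1}$ bits. Apply Lemma~\ref{lem:copy} to $X$ and $(\Theta,\bW,P)$, obtaining $X'$, and put $\Theta'=(\Theta,\bW,P,\bU)$. Then $(X',\Theta')$ is admissible. Since $\bW$ is independent of $(X,\Theta)$, Lemma~\ref{lem:cost}(a) gives
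\[
\cost(X'\mid\Theta')\leq\cost(X\mid\Theta)+kT^{k-1}.
\]

For each of the $r$ functions $g$, the new conditional mean is $p'_g=\E[g(X_\bU)\mid\Theta']$, by Lemma~\ref{lem:copy}(ii). Hence $\E[p'_g\mid\Theta]=p_g$, and the energy increases by exactly $\sum_g\E(p'_g-p_g)^2$. Now expand the box norm in \eqref{eq:irregular}, taking $\bu^0$ and $\bu^1$ to be the restrictions of $\bU$ and $\bW$ to $e$. The product
\[
Z=\prod_{\omega\neq0}\big(f^X(\bu^\omega)-p_f\big)
\]
is determined by $\Theta'$ and satisfies $|Z|\leq1$. Therefore
\[
\delta<\E\big[(f(X_\bU)-p_f)Z\big]=\E\big[(p'_f-p_f)Z\big]\leq\big(\E(p'_f-p_f)^2\big)^{1/2},
\]
so the energy increases by more than $\delta^2$.

After at most $r/\delta^2$ such steps, we reach an admissible pair for which \eqref{eq:irregular} fails for every $f$. It satisfies (b), and (a) with $C=kr/\delta^2$. By Markov's inequality, with probability at least $1-\eta$ we have $\|f^X-p_f\|_\square\leq\eta/2$ for all $f$. In that case the density of $f^X$ is within $\eta/2$ of $p_f$ by \eqref{eq:CS}, and the triangle inequality gives (c).
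\end{proof}

\section{Bounds in the blowup theorems}\label{sec:bounds}

Let $p=(p_e)_{e\in E(H)}$ be a vector with entries in $(0,1]$. Given an ordering of the vertices of $H$, let $E_i$ be the set of edges whose last vertex is $i$. If $E_i$ is nonempty, choose $e_i\in E_i$ with $p_{e_i}$ minimal, and put
\[
w_i=\prod_{e\in E_i\setminus\{e_i\}}\frac1{p_e}.
\]
Otherwise put $w_i=1$. Define $w(p)$ to be the minimum of $\max_iw_i$ over all orderings. Call an array $X$ over $V$ with $h$ rows \emph{$(\eta,p)$-good} for $G$ if, for each $e\in E(H)$, the function $G^X_e$ is $\eta$-quasirandom with density at least $p_e$.

\begin{proposition}\label{prop:good}
For every $H$ and $p_0\in(0,\frac12]$, there are an integer $s$ and a number $\eta>0$ with the following property. Let $C>0$, let $t$ be large in terms of $H$, $p_0$ and $C$, and let $p$ have entries in $[p_0,1]$. If the set of $st$-arrays that are $(\eta,p)$-good for $G$ has density at least $2^{-Ct^{k-1}}$, then
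\[
\rho(H[t],G)\geq2^{-Kt^k},\qquad\text{where }K=O_H\big(w(p)\log\tfrac1{p_0}\big).
\]
\end{proposition}

\begin{proof}
Put $s=\lceil34h\,p_0^{-e(H)}\rceil$ and $n=e(H)s^k$, and choose $\eta$ with $2^nn\eta\leq\frac18$. Relabel the vertices so that $1,\dots,h$ is an ordering attaining $w(p)$, and let $n_i=\lceil16hw_i\rceil$. Since $w_i\leq p_0^{1-e(H)}$, we have $sp_0\geq2n_i$.

We describe a protocol on lists $x_1,\dots,x_h\in V^s$ that selects indices $a_1,\dots,a_h$ in turn. Suppose that $a_1,\dots,a_{i-1}$ have been selected. Say that $a\in[s]$ \emph{suits} an edge $e\in E_i$ if $x_i[a]$ forms an edge of $G$ with the vertices $x_j[a_j]$ for $j\in e\setminus\{i\}$. The speaker $e$ can decide this.

If $E_i$ is empty, take $a_i=1$. Otherwise $e_i$ announces the first $n_i$ indices that suit it, or reports failure if there are too few. Every other edge in $E_i$ then announces which of these $n_i$ indices suit it. We let $a_i$ be the first of them that suits all of $E_i$, and fail if there is none. After a failure, the remaining messages are filled with zeros. If there is no failure, the transcript certifies $H$. The length of the protocol is
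\[
b=O_H(w(p)\log s)=O_H\big(w(p)\log\tfrac1{p_0}\big).
\]

The run of the protocol depends only on the $n$ bits recording, for each $e\in E(H)$ and $\mathbf a\in[s]^e$, whether $(x_i[a_i])_{i\in e}\in G$. Suppose first that these bits are independent, with means at least $p_e$. The bits for edges in $E_i$ are not examined before step $i$. The number of indices that suit $e_i$ is binomial with mean at least $2n_i$. By Chebyshev's inequality, it is less than $n_i$ with probability at most $2/n_i\leq1/(8h)$. The probability that no announced index suits the other edges is at most $e^{-n_i/w_i}\leq1/(8h)$. So in this case the protocol succeeds with probability at least $\frac34$.

Now let $X$ be uniform on the set of $(\eta,p)$-good $st$-arrays. Cut each row into $t$ consecutive lists of length $s$. This turns $X$ into a $t$-array over $V^s$ of cost at most $Ct^{k-1}\leq t^k$. Goodness is preserved by permuting any row. Hence a random transversal of the $t$-array is distributed as the result of choosing a good array and then $s$ distinct random positions in each of its rows.

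For large $t$, choosing the positions independently instead changes probabilities by at most $hs^2/(st)\leq\frac18$. For each fixed good array, Lemma~\ref{lem:counting} then shows that the $n$ bits are within total variation distance $2^nn\eta\leq\frac18$ of independent bits with means at least $p_e$. Thus the protocol succeeds on a random transversal with probability at least $\frac12$. Proposition~\ref{prop:protocol}(b) gives the result with $K=2(b+1)$.
\end{proof}

\begin{lemma}\label{lem:order}
If $\prod_ep_e\geq\gamma$, then $w(p)\leq\gamma^{-(k-1)/(k+1)}$. If $H$ has degeneracy $d$ and $p_e=p_0$ for all $e$, then $w(p)\leq p_0^{1-d}$.
\end{lemma}

\begin{proof}
The second statement is immediate. For the first, give each edge the weight $\log(1/p_e)$, so that the total weight is at most $L=\log\frac1\gamma$. Build the ordering from the end, each time removing a vertex $i$ of least weighted degree in the remaining induced subhypergraph. Suppose that $j$ vertices remain.

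If $j\leq k$, then $w_i=1$. Otherwise $i$ has weighted degree at most $kL/j$ and lies in at most $\binom{j-1}{k-1}$ remaining edges, the heaviest of which is omitted from $w_i$. So
\[
\log w_i\leq\frac kj\left(1-\binom{j-1}{k-1}^{-1}\right)L.
\]
The coefficient of $L$ equals $\frac{k-1}{k+1}$ for $j=k+1$ and for $j=k+2$. For $j\geq k+3$ and $k\geq3$, it is at most $\frac k{k+3}\leq\frac{k-1}{k+1}$. For $k=2$ it is $\frac{2(j-2)}{j(j-1)}$, which is at most $\frac13$ because $(j-3)(j-4)\geq0$.
\end{proof}

In each of the next three proofs we show that $\rho(H[t],G)\geq2^{-Kt^k}$ for some $K\geq 1$ and all $t$ above a threshold that does not depend on $G$. For large $N$, Lemma~\ref{lem:distinct} then yields a blowup of order $\Omega_H\big((\log N/K)^{1/(k-1)}\big)$. We may always decrease the value of $\eta$ given by Proposition~\ref{prop:good}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
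Let $p_0=2^{-e(H)-2}\gamma$, and take $s$ and $\eta\leq\gamma/(4e(H))$ from Proposition~\ref{prop:good}. Apply Theorem~\ref{thm:regular} to $G$ with $m=h$ and $T=st$.

By part (b) of that theorem, the expected fraction of transversals of $X$ that are homomorphisms from $H$ is $\rho(H,G)\geq\gamma$. So this fraction is at least $\gamma/2$ with probability at least $\gamma/2$. With probability at least $\gamma/4$, the conclusion of part (c) holds as well. In that case Lemma~\ref{lem:counting}, with one position in each row, shows that the densities $\alpha_e$ of the functions $G^X_e$ satisfy
\[
\prod_e\alpha_e\geq\gamma/2-e(H)\eta\geq\gamma/4.
\]
Rounding each $\alpha_e$ down to a power of $2$ gives a vector $p$ with $\prod_ep_e\geq p_0$, for which $X$ is $(\eta,p)$-good.

The number of possible vectors $p$ is bounded in terms of $H$ and $\gamma$. So one of them occurs with probability $\Omega_{H,\gamma}(1)$. By Lemma~\ref{lem:cost}(c), the $(\eta,p)$-good arrays have density at least $2^{-O_{H,\gamma}(t^{k-1})}$. Proposition~\ref{prop:good} and Lemma~\ref{lem:order} now give
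\[
K=O_H\big(\gamma^{-(k-1)/(k+1)}\log\tfrac1\gamma\big).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ES}]
Fix $m\geq h$ with $\ex(m,H)\leq(\pi(H)+\eps/4)\binom mk$. Let $p_e=p_0=\eps/2$ for all $e$, and take $s$ and $\eta\leq\eps/20$ from Proposition~\ref{prop:good}. Apply Theorem~\ref{thm:regular} to $G$ with $m$ rows and $T=st$. Let $\alpha_e$ be the density of $G^X_e$, and let $\bar\alpha$ be the average of $\alpha_e$ over all $k$-sets $e\subseteq[m]$.

For large $N$, part (b) gives $\E\bar\alpha\geq\pi(H)+0.9\eps$. So $\bar\alpha\geq\pi(H)+0.8\eps$ with probability at least $\eps/10$. With probability at least $\eps/20$, all the functions $G^X_e$ are also $\eta$-quasirandom. In that case at least $(\pi(H)+0.3\eps)\binom mk$ of the sets $e$ have $\alpha_e\geq\eps/2$, and so these sets contain a copy of $H$. The corresponding $h$ rows of $X$ form an $(\eta,p)$-good array.

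One of the at most $m^h$ ordered choices of rows works with probability at least $\eps/(20m^h)$. By Lemma~\ref{lem:cost}(c), the arrays in which those rows are good have density at least $2^{-O_{H,\eps}(t^{k-1})}$. This is also the density of the good arrays with $h$ rows. Proposition~\ref{prop:good} and Lemma~\ref{lem:order} give $K=O_H(\eps^{1-d}\log\frac1\eps)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ramsey}]
Let $G_1,\dots,G_q$ be the color classes, and add the tuples with repeated entries to $G_1$. Let $m=r(H;q)$, let $p_e=p_0=1/q$ for all $e$, and take $s$ and $\eta\leq\frac12$ from Proposition~\ref{prop:good}. Apply Theorem~\ref{thm:regular} to $G_1,\dots,G_q$ with $m$ rows and $T=st$.

Give each $k$-set $e\subseteq[m]$ a color $c$ for which $(G_c)^X_e$ has density at least $1/q$. This coloring contains a monochromatic copy of $H$. So for some color $c$ and some ordered choice of $h$ rows, those rows are $(\eta,p)$-good for $G_c$ with probability at least $1/(2qm^h)$. As in the previous proof, $\rho(H[t],G_c)\geq2^{-Kt^k}$ with $K=O_H(q^{d-1}\log q)$, for all large $t$. Apply this with $2ht$ in place of $t$, and use Lemma~\ref{lem:distinct}. The vertices that it supplies are distinct, so the added tuples play no role.
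\end{proof}

\section{A bound for all densities}\label{sec:uniform}

To prove Theorem~\ref{thm:uniform}, we run a protocol directly on uniformly random lists. The edges need not behave independently, so we choose the lengths of the lists according to how the copies of $H$ cluster.

Let $\mu$ denote the uniform measure on any product of the sets $V_i$. For $F\subseteq\prod_{i\in S}V_i$ and $J\subseteq S$, let $\deg_F(x_J)$ be the fraction of the extensions of $x_J$ to $S$ that lie in $F$.

\begin{lemma}\label{lem:second}
Let $F\subseteq\prod_{i\in S}V_i$ be nonempty, let $s_i$ be positive integers, and let $A\geq1$. Suppose that
\[
\deg_F(x_J)\leq A\,\mu(F)\prod_{i\in J}s_i
\]
for every nonempty $J\subseteq S$ and every $x\in F$. Then independent uniform lists in $V_i^{s_i}$ have a transversal in $F$ with probability at least $2^{-|S|}/A$.
\end{lemma}

\begin{proof}
Let $Z$ count the tuples of indices that select an element of $F$, so that $\E Z=\mu(F)\prod_is_i$. Two tuples that agree exactly on $J$ both count with probability $\E\deg_F(x_J)^2\leq\mu(F)\max\deg_F(x_J)$. Summing over such pairs gives at most $A(\E Z)^2$ for each $J\subseteq S$. Now use $\Pr(Z>0)\geq(\E Z)^2/\E Z^2$.
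\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:uniform}]
Let $\rho(H,G)\geq\gamma$. Choose nonempty sets $V_i\subseteq V$ maximizing $\lambda\prod_i(|V_i|/N)^{1/2}$, where $\lambda=\mu(M)$ and $M\subseteq\prod_iV_i$ is the set of homomorphisms from $H$ to $G$. Then $\lambda\geq\gamma$ and $\prod_i|V_i|/N\geq\gamma^2$. Put $B=\lambda^{1-1/k}$ and write $\deg=\deg_M$.

We will give a protocol of length $O_H(1/B)$ that certifies $H$ on uniform lists with probability $\Omega_H(1)$. Apply Proposition~\ref{prop:protocol}(b) to the uniform array, which has cost $0$. This gives $\rho(H[t],G)\geq2^{-Kt^k}$ for all $t$, with $K=O_H(\gamma^{-(k-1)/k})$, and the theorem follows from Lemma~\ref{lem:distinct}.

Suppose that the vertices of $V_i$ with $\deg(x_i)>2h\lambda$ form a fraction $\beta>0$ of $V_i$. By maximality, their average degree is at most $\lambda\beta^{-1/2}$. So $\beta^{1/2}\leq1/(2h)$, and these vertices lie in a part of $M$ of measure at most $\lambda/(2h)$. Hence the set $M_0$ of those $x\in M$ with $\deg(x_i)\leq2h\lambda$ for all $i$ has measure at least $\lambda/2$.

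\smallskip
\emph{Case 1: for some $I$ with $2\leq|I|\leq k$, the $x\in M$ with $\deg(x_I)\geq B$ have measure at least $2^{-h-2}\lambda$.}
Then $F=\{x_I:\deg(x_I)\geq B\}$ has $\mu(F)\geq2^{-h-2}\lambda$. Use lists of length $\lceil1/\mu(F)\rceil$ on $I$, and of length $\lceil1/B\rceil$ elsewhere. The speaker $I$ announces the first $a$ with $(x_i[a])_{i\in I}\in F$, if there is one. Then, for each $a'\leq\lceil1/B\rceil$, every edge of $H$ reports whether it is present when we use index $a$ on $I$ and index $a'$ elsewhere. This takes $O_H(1/B)$ bits and succeeds with probability at least $(1-1/e)^2$.

\smallskip
From now on assume that Case 1 fails, so that $h>k$. Let $M_1$ be the set of $x\in M_0$ with $\deg(x_I)<B$ whenever $2\leq|I|\leq k$. Then $\mu(M_1)\geq\lambda/4$.

\smallskip
\emph{Case 2: for each $S$ of size $k+1$, the $x\in M_1$ with $\deg(x_S)>\lambda^{1/k^2}$ have measure at most $2^{-h-3}\lambda$.}
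Deleting all of these leaves a set $M_2$ of measure at least $\lambda/8$. Use lists of length $s=\lceil\lambda^{-(k-1)/k^2}\rceil$. We have
\[
\lambda s^2\geq B,\qquad\lambda s^{k+1}\geq\lambda^{1/k^2},\qquad\lambda s^{k+2}\geq1.
\]
So $\deg(x_J)\leq2h\lambda s^{|J|}$ for all $x\in M_2$ and all nonempty $J$. By Lemma~\ref{lem:second}, the lists have a transversal in $M_2$ with probability $\Omega_H(1)$. Each edge of $H$ simply announces all of its $s^k=O_H(1/B)$ bits.

\smallskip
\emph{Case 3: the condition of Case 2 fails for some $S$.}
For each power of two $m$ with $1\leq m<2\lambda^{-1/k^2}$, let
\[
F_m=\{x_S:x\in M_1,\ 1/m\leq\deg(x_S)<2/m\}.
\]
Then $\sum_m2\mu(F_m)/m>2^{-h-3}\lambda$. Since $k\geq3$, we have $\sum_mm^{1/(k-1)-1}<4$. So for some $m$, the set $F=F_m$ satisfies
\[
\mu(F)\geq c\lambda m^{1/(k-1)},\qquad\text{where }c=2^{-h-6}.
\]
Put $\sigma=\lambda^{-1/k}m^{-1/(k-1)}$ and $s=\lceil\sigma\rceil$. The upper bound on $m$ gives $m\leq4\sigma$, and hence $s\leq5\sigma$. Also $\mu(F)\sigma\geq cB$ and $\sigma^{k-1}m=1/B$.

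Write $S=I\cup\{j\}$ with $|I|=k$. Use lists of length $s$ on $I$, and of length $m$ elsewhere. We check that Lemma~\ref{lem:second} applies to $F$ with $A=O_H(1)$. For $x\in F$ and $J\subsetneq S$ we have $\deg_F(x_J)\leq m\deg(x_J)$, which gives the following bounds.
\begin{itemize}
\item If $J=\{j\}$, then $\deg_F(x_J)\leq2h\lambda m=O_H(\mu(F)m)$.
\item If $J=\{i\}$ with $i\in I$, then $\deg_F(x_J)\leq2h\lambda m\leq4hB=O_H(\mu(F)s)$.
\item If $2\leq|J|\leq k$, then $\deg_F(x_J)\leq mB=O_H(\mu(F)sm)$, while the lengths of the lists on $J$ have product at least $sm/4$.
\item If $J=S$, then $\deg_F(x_J)=1$, while $\mu(F)s^km\geq c$.
\end{itemize}
So the lists on $S$ have a transversal in $F$ with probability $\Omega_H(1)$. Given this, with probability at least $1-1/e$ it extends to an element of $M$ that uses one common index in all lists outside $S$.

We therefore consider only selections with a common index outside $S$. Each edge $e\neq I$ of $H$ announces its bits for all such selections. Since $|e\cap I|\leq k-1$, this takes at most
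\[
\max\{s^{k-1}m,\ s^{k-2}m^2\}=O_H(1/B)
\]
bits. The speaker $I$ now knows which of these selections are homomorphisms. It announces the first one, if there is any, using $O_H(\log\frac2\lambda)$ bits.
\end{proof}

\section{Concluding remarks}\label{sec:conclusion}

The main question is whether $c_H(\gamma)=\Theta_H\big((\log\frac1\gamma)^{-1/(k-1)}\big)$ for every $k$-graph $H$. Proposition~\ref{prop:good} reaches this order when $w(p)=O_H(1)$, that is, when the vertices can be ordered so that each is the last vertex of at most one sparse edge. This includes a regular triple of densities $\frac12,\sqrt\gamma,\sqrt\gamma$, which is the example given in \cite{FWZ} as an obstacle to the method used there. Any shorter protocol for finding $H$ in sparse random hypergraphs would improve Theorem~\ref{thm:main}. However, this task resembles set intersection, and we expect that protocols alone cannot give a subpolynomial bound.

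The dependence is optimal when the players may accept any outcome. Given a $q$-coloring of the $k$-subsets of $V$, let each $k$-subset of $[h]$ announce its color. Proposition~\ref{prop:protocol}(a) and Lemmas~\ref{lem:cost}(b) and~\ref{lem:distinct} then give $h$ disjoint sets of size $\lfloor\delta_h(\log N/\log q)^{1/(k-1)}\rfloor$, every $k$ of which span a monochromatic complete $k$-partite $k$-graph. A random coloring shows that this order is best possible. It would be interesting to know whether the factor $q^{d-1}$ in Theorem~\ref{thm:ramsey} can likewise be removed, and whether the factor $\eps^{d-1}$ in Theorem~\ref{thm:ES} is needed for any $H$.

\end{document}
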